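\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{thm}{Theorem}[section]
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Gn}{\mathbb{G}_n}
\newcommand{\hs}[1]{\|#1\|_{\mathrm{HS}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Av}{Av}

\begin{document}
\title[Strong Approximation over VC Classes]{Strong Approximation over Vapnik--Chervonenkis Classes: An Innovation Approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the empirical process of $n$ independent observations from an arbitrary distribution, indexed by a bounded class of functions whose uniform $L^2$ covering numbers are $O(\delta^{-V})$, with $V>2$. By means of an innovation martingale transform, we construct a Brownian bridge whose uniform distance to this process is of order $n^{-1/V}$, without any logarithmic factor. We also prove that this rate cannot be improved. In particular, the exact worst-case rate of strong approximation over classes of sets of VC dimension $v\ge2$ is $n^{-1/(2v)}$. As a further application, normalized sums of $n$ i.i.d.\ vectors in $[-1,1]^N$ admit a Gaussian coupling with vanishing error in the maximum norm as soon as $N=o(n)$, and this condition is sharp.
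\end{abstract}

\maketitle

\section{Introduction}

Consider i.i.d.\ observations $X_1,\ldots,X_n$ with law $P$ on an arbitrary measurable space, and a class $\F$ of bounded measurable functions on that space. The \emph{empirical process} indexed by $\F$ is
\[
\Gn(f)=\frac1{\sqrt n}\sum_{i=1}^n\big(f(X_i)-Pf\big),\quad f\in\F,
\]
where $Pf=\int f\,\dd P$. If $\F$ is not too large, then $\Gn$ converges weakly to a \emph{$P$-Brownian bridge} $B_P$, the centered Gaussian process with covariance $P(fg)-Pf\,Pg$.

A \emph{strong approximation} places $\Gn$ and $B_P$ on one probability space in such a way that
\begin{equation}\label{dist}
\sup_{f\in\F}|\Gn(f)-B_P(f)|
\end{equation}
is small. One such construction gives a Gaussian approximation, with an error bound, for all Lipschitz functionals of $\Gn$ at once. The model result is that of \citet{kmt}, who found the optimal rate $n^{-1/2}\log n$ for the half-lines of $\mathbb R$. For background on empirical processes we refer to \citet{vw}.

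The question studied here is how small (\ref{dist}) can be made for a \emph{Vapnik--Chervonenkis (VC) type} class, that is, one that can be covered by $O(\delta^{-V})$ balls of radius $\delta$ in $L^2(\nu)$, uniformly in the probability measure $\nu$. A class of sets of VC dimension $v$ has this property with $V=2v$, and the half-spaces of $\mathbb R^d$ have it with $V=2d$.

The question goes back at least to \citet{dp}, and it has been approached in two ways. The first restricts $\Gn$ to a net and applies a coupling for random vectors. This works for every $P$ and leads to the rate $n^{-1/(2+5V)}$ of \citet{bm}, up to logarithms. Inserting the Wasserstein bounds of \citet{zhai} or \citet{emz} into the same argument gives $n^{-1/(2+2V)}$, again up to logarithms. The second way extends the dyadic construction of Koml\'os, Major and Tusn\'ady; see \citet{massart}, \citet{kolt}, \citet{rio} and \citet{cy}. For the uniform law on $[0,1]^d$ and VC classes of sets with bounded perimeter, such as half-spaces, Rio's rate is $n^{-1/(2d)}\sqrt{\log n}$, while \citet{beck} proved the lower bound $n^{-1/(2d)}$ for balls. These faster rates need geometric structure in both $P$ and $\F$. The gap between the two approaches persists in recent work; see the comparison in App.\ E.2 of \citet{cmu}. The couplings of \citet{cck} concern only the supremum of $\Gn$, and do not bound (\ref{dist}).

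We show that the entropy condition alone gives the rate $n^{-1/V}$, for every $V>2$ and every $P$. One step of our construction resembles the innovation martingale transform of \citet{khm81,khm93}, as used by \citet{cel} in testing for copulas. There, a Wiener process carrying a drift with random coefficients is compensated and normalized. The outcome is a standard Wiener process, although the transformation depends on the model, and no information is lost. Here, the random signs of the symmetrized empirical process are stochastic integrals of innovations. We may rotate the innovations in any predictable, data-dependent way and still have a standard Wiener process. We use the rotation to steer the coupling error.

We also show that the rate is exact. It is attained for every $V>2$ by a class of functions, and for every integer $v\ge2$ by a class of half-spaces of VC dimension $v$.

Two ideas are borrowed. Coupling a sum with a Gaussian vector through a martingale embedding and a comparison of instantaneous covariances is the method of \citet{emz}. The steering comes from discrepancy theory, where logarithmic factors were removed by \citet{spencer} and \citet{mat95}, and by a controlled random walk in \citet{lm}; our potential function is the regularized maximum of \citet{pv}. In discrepancy theory the signs may be chosen freely. Here they must keep their prescribed law, and the main technical work is a covariance comparison that makes steering possible under this constraint.

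That comparison is stated in Section 2. Section 3 describes the transformation. Section 4 contains the upper bound, our first main result, and Section 5 the matching lower bounds, our second. In Section 6 we specialize to classes of sets and to high-dimensional vectors. All proofs are collected in Section 7.

\section{Comparing two covariance matrices}\label{sec.2}

We make the following assumptions on $\F$, and none on $P$.\\

\textbf{A1.} The members of $\F$ are measurable functions with values in $[-1,1]$, and each is a pointwise limit of a sequence from a fixed countable subclass $\F_0$.\\

\textbf{A2.} There are $A\ge1$ and $V>2$ such that, for every probability measure $\nu$ and every $\delta\in(0,1]$, the class $\F$ can be covered by at most $A\delta^{-V}$ balls of radius $\delta$ in $L^2(\nu)$.\\

We fix $p\ge2$ and write $\|\cdot\|_p$ for the $L^p$ norm of a random variable. The notation $a\lesssim b$ means $a\le Cb$, where $C$ depends on $A$, $V$ and $p$ only. Put
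\[
\alpha=\frac2V\in(0,1),\qquad \kappa=\frac{(1-\alpha)^2}{8},\qquad \eta=\frac{\alpha\kappa}{32},\qquad \sigma=n^{(1-\alpha)/2}.
\]
Thus $\sigma=\sqrt n\,n^{-1/V}$ is the error we aim at, on the scale of sums. In Sections 2 and 3 the class $\F$ is finite; no constant will depend on its size.

Take $2n$ observations and form the pairs $Z_i=(X_i,X_{n+i})$, with law $Q=P\times P$. Let $\Hc$ consist of the functions
\[
h_f(x,x')=\tfrac12\big(f(x)-f(x')\big),\quad f\in\F.
\]
Averaging the two margins of a measure on pairs shows that $\Hc$ also satisfies A2. Hence, for every $\nu$ and every real $k\ge1$, there is a subset $\Hc'\subset\Hc$ with
\begin{equation}\label{net}
|\Hc'|\le k,\qquad \max_{h\in\Hc}\min_{h'\in\Hc'}\nu(h-h')^2\lesssim k^{-\alpha}.
\end{equation}

Let $s^*$ be the largest integer with $2^{\alpha s^*}\le\sigma$. For $s=0,\ldots,s^*$, let $\Hc_s$ be the set in (\ref{net}) with $\nu=Q$ and $k=2^sn$. Let $(h_j)_{j\in J_0}$ list the functions $\pm h$, $h\in\Hc_0$. For $s\ge1$, let $(h_j)_{j\in J_s}$ list the functions $\pm(h-h')$, where $h\in\Hc_s$ and $h'$ is a fixed nearest element of $\Hc_{s-1}$. The index sets $J_s$ are taken disjoint, with union $J$, and $\mathbf h=(h_j)_{j\in J}$. Then $|J_s|\le2^{s+1}n$ and
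\begin{equation}\label{incr}
nQh_j^2\lesssim\sigma^22^{-\alpha s},\quad j\in J_s,\ s\ge1.
\end{equation}

We call a vector of weights $w=(w_j)_{j\in J}$ \emph{admissible} if
\begin{equation}\label{adm}
w_j=4^{\eta s}n^\eta q_j^{1+\eta},\quad j\in J_s,
\end{equation}
where the $q_j$ are positive and sum to one over each $J_s$. For covariance matrices $S,S'$ indexed by $J$, let
\[
d_w^2(S,S')=\min\sum_{j\in J}w_jE(\xi_j-\xi_j')^2,
\]
the minimum being over jointly Gaussian $\xi\sim N(0,S)$ and $\xi'\sim N(0,S')$.

\begin{thm}\label{thm.1}
Let $\gamma_1,\ldots,\gamma_n$ be i.i.d.\ with values in $[0,1]$ and independent of the $Z_i$, and let $S=\sum_{i=1}^n\gamma_i^2\,\mathbf h(Z_i)\mathbf h(Z_i)^\T$. Under Assumptions A1--A2,
\[
\Big\|\sup_{w\ \mathrm{admissible}}d_w^2(S,ES)\Big\|_p\lesssim\sigma^2\,(E\gamma_1^2)^{(1-\alpha)/(2p)}.
\]
\end{thm}

\begin{rem}
If $q$ is essentially spread evenly over $k$ indices of $J_0$, their total weight is $(n/k)^\eta$. So any $k$ functions of the net can be matched with average squared error of order $\sigma^2(k/n)^\eta$, even when they are selected after seeing the data. This will allow us to slow down the few error coordinates that have become large.
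\end{rem}

\section{Transforming random signs into a Gaussian process}\label{sec.3}

Let $\varepsilon_1,\ldots,\varepsilon_n$ be fair random signs and $B_1,\ldots,B_n$ standard Wiener processes, all independent of each other and of the data. We reveal the signs gradually, through
\[
Y_i(t)=B_i(t)+t\varepsilon_i,\quad t\ge0.
\]
Like the limit process of \citet{cel}, $Y_i$ is a Wiener process plus a known function with a random coefficient. Let $W'$ be a further independent standard Wiener process in $\mathbb R^J$. We use the filtration generated by the $Y_i$ and $W'$, with all the $Z_i$ known at time $0$.

By Bayes' formula, the conditional mean of $\varepsilon_i$ at time $t$ is $\tanh Y_i(t)$. The \emph{innovations}
\[
W_i(t)=Y_i(t)-\int_0^t\tanh Y_i(u)\,\dd u
\]
are therefore martingales, and by L\'evy's characterization they form a standard Wiener process $W$ in $\mathbb R^n$. Put $\gamma_i(t)=1-\tanh^2Y_i(t)$. It\^o's formula gives $\dd\tanh Y_i=\gamma_i\,\dd W_i$, so that
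\begin{equation}\label{rep}
\varepsilon_i=\int_0^\infty\gamma_i\,\dd W_i,\qquad \int_0^\infty E\gamma_i^2(t)\,\dd t=1,\qquad E\gamma_i^2(t)\le4e^{-t/2}.
\end{equation}
For the last bound, note that $\gamma_i(t)\le1$ is the conditional variance of $\varepsilon_i$, so its mean is at most $E(\varepsilon_i-\operatorname{sign}Y_i(t))^2$.

Let $K(t)$ be the $J\times n$ matrix with entries $\gamma_i(t)h_j(Z_i)$, and put $S(t)=K(t)K(t)^\T$ and $\Sigma(t)=ES(t)$. Given a predictable $J\times n$ matrix $O(t)$ of operator norm at most one, define
\begin{equation}\label{rot}
\widetilde W(t)=\int_0^tO\,\dd W+\int_0^t(\Id-OO^\T)^{1/2}\,\dd W',
\end{equation}
and
\[
M(t)=\int_0^tK\,\dd W,\qquad \widetilde M(t)=\int_0^t\Sigma^{1/2}\,\dd\widetilde W,\qquad \Delta=M-\widetilde M.
\]
Then $M(\infty)=\sum_i\varepsilon_i\mathbf h(Z_i)$. Whatever $O$ is, $\widetilde W$ is a standard Wiener process in our filtration. Hence $\widetilde M(\infty)$ is centered Gaussian with covariance $nQ(\mathbf h\mathbf h^\T)$, and it is independent of the data.

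It remains to choose $O$. For $y\in\mathbb R^J$, let
\begin{equation}\label{pot}
\omega(y)=\sum_{s=0}^{s^*}\max_{\pi}\Big\{\sum_{j\in J_s}\pi_jy_j+\sigma4^{-\eta s}n^{-\eta}\sum_{j\in J_s}\pi_j^{1-\eta}\Big\},
\end{equation}
where the $s$th maximum is over probability vectors on $J_s$. Denote the unique maximizers by $\pi_j(y)$, and let $w(y)$ be given by (\ref{adm}) with $q_j=\frac12(\pi_j(y)+|J_s|^{-1})$. The instantaneous covariance of $\Delta$ is
\[
C=S+\Sigma-KO^\T\Sigma^{1/2}-\Sigma^{1/2}OK^\T.
\]
As $O$ ranges over the contractions, $\Sigma^{1/2}OK^\T$ ranges over all cross-covariances compatible with $S$ and $\Sigma$. Fix a horizon $t_0$ and an equally spaced grid on $[0,t_0]$, and let $[t]$ be the last grid point not exceeding $t$. For $t\le t_0$ we take for $O(t)$ a measurably selected minimizer of $\sum_jw_j(\Delta([t]))C_{jj}(t)$, so that
\begin{equation}\label{steer}
\sum_{j}w_j(\Delta([t]))\,C_{jj}(t)=d^2_{w(\Delta([t]))}\big(S(t),\Sigma(t)\big).
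\end{equation}
This defines $\Delta$ successively on the grid intervals. For $t>t_0$ we put $O(t)=0$. With a long horizon and a fine grid, the construction yields the following.

\begin{thm}\label{thm.2}
Let $\F$ be finite. Under Assumptions A1--A2 there is, on an extended probability space, a $P$-Brownian bridge $B'$ independent of $X_1,\ldots,X_{2n}$ such that
\[
\Big\|\max_{f\in\F}\Big|\sum_{i=1}^n\varepsilon_ih_f(Z_i)-\sqrt{n/2}\,B'(f)\Big|\Big\|_p\lesssim\sigma.
\]
\end{thm}

\begin{rem}
The potential (\ref{pot}) exceeds the sum of the maxima over the $J_s$ by $O(\sigma)$, and its Hessian is bounded by a multiple of $\sigma^{-1}\diag w(y)$. The usual exponential soft maximum would cost a factor $\sqrt{\log n}$. The price of avoiding it is the power $1+\eta$ in (\ref{adm}), which Theorem \ref{thm.1} allows for.
\end{rem}

\section{Strong approximation: upper bound}

Keeping one member of each pair $Z_i$, as decided by $\varepsilon_i$, gives a sample of size $n$. Theorem \ref{thm.2} says that the fluctuation created by this selection is close to a Gaussian process independent of the larger sample. Repeating the argument with sample sizes $2n,4n,\ldots$ gives our first main result. Brownian bridges are taken in their $L^2(P)$-continuous versions, which exist by A2 and Dudley's entropy bound.

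\begin{thm}\label{thm.3}
Suppose that Assumptions A1--A2 hold, and let $1\le p<\infty$. For every $P$ and $n\ge1$, on any probability space carrying $X_1,\ldots,X_n$ and an independent uniform variable, there is a $P$-Brownian bridge $B_P$ such that
\[
\Big\|\sup_{f\in\F}|\Gn(f)-B_P(f)|\Big\|_p\le Cn^{-1/V},
\]
where $C$ depends on $A$, $V$ and $p$ only.
\end{thm}

\begin{rem}
The restriction $V>2$ is necessary. For $V=2$ the half-lines require an extra factor $\log n$ \citep{kmt}, and for $V<2$ a single indicator already forces an error of order $n^{-1/2}$. Note also that the bridge is constructed for each $n$ separately; we make no claim about a sequential approximation by a Kiefer process.
\end{rem}

\section{Strong approximation: lower bounds}

We now turn to the optimality of Theorem \ref{thm.3}. For $d\ge2$, let $\mathcal U_d$ be the class of upper half-spaces
\[
\{x\in\mathbb R^d:x_d\ge b_0+b_1x_1+\cdots+b_{d-1}x_{d-1}\},
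\]
which has VC dimension $d$. Also, let $\chi_1,\chi_2,\ldots$ be the Walsh functions on $[0,1]$, ordered so that the first $2^l$ of them span the step functions on the dyadic intervals of length $2^{-l}$. Our second main result follows the Fourier approach to lower bounds of \citet{beck}; for the corresponding discrepancy bound see \citet{alex}.

\begin{thm}\label{thm.4}
The following hold for every sequence of couplings of $\Gn$ and $B_P$.

\textup{(a)} If $P$ is uniform on $[0,1]^d$, there is $c=c(d)>0$ such that, with probability tending to one,
\[
\sup_{H\in\mathcal U_d}|\Gn(H)-B_P(H)|\ge cn^{-1/(2d)}.
\]

\textup{(b)} If $P$ is uniform on $[0,1]$ and $a\in(0,1]$, there is $c=c(a)>0$ such that, with probability tending to one,
\[
\max_{k\le an}|\Gn(\chi_k)-B_P(\chi_k)|\ge c.
\]
\end{thm}

\begin{rem}
The class $\{k^{-1/V}\chi_k:k\ge1\}$ satisfies A2 with $A=2$, since its members with $k\ge\delta^{-V}$ lie within $\delta$ of zero. By part (b), every coupling over this class has error at least $cn^{-1/V}$ with probability tending to one. So Theorem \ref{thm.3} is sharp up to the constant for every real $V>2$.
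\end{rem}

\section{Examples and applications}

\subsection{Classes of sets}

Suppose that a class of sets satisfies A1 and picks out $O(m^v)$ subsets from any $m$ points, with $v>1$. The packing lemma of \citet{haussler}, in the form of Lemma 5.14 of \citet{mat99}, states that a $\delta$-separated subfamily in $L^1(\nu)$ has $O(\delta^{-v})$ members. It is formulated for empirical measures $\nu$, and extends to all $\nu$ by the law of large numbers. Thus A2 holds with $V=2v$, and Theorem \ref{thm.3} gives the rate $n^{-1/(2v)}$ for every $P$.

By Sauer's lemma this covers classes of VC dimension $v\ge2$. Theorem \ref{thm.4}(a) then shows that $n^{-1/(2v)}$ is the exact worst-case rate for such classes.

The class of all closed half-spaces in $\mathbb R^d$ picks out $O(m^d)$ subsets. For $d\ge2$ we obtain the rate $n^{-1/(2d)}$ under every law on $\mathbb R^d$, with no condition on densities or support. Under the uniform law this removes the factor $\sqrt{\log n}$ from the rate in probability given by \citet{rio}, and no further improvement is possible.

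\subsection{High-dimensional vectors}

Let the $X_i$ take values in $[-1,1]^N$, with an arbitrary covariance matrix, and let $0<b<1/2$. The $N$ functions $x\mapsto N^{-b}x_j$ satisfy A2 with $A=1$ and $V=1/b$: one ball suffices if $\delta\ge N^{-b}$, and otherwise $N\le\delta^{-V}$. Theorem \ref{thm.3} therefore gives a vector $\xi\sim N(0,\operatorname{Cov}X_1)$ with
\[
\Big\|\max_{j\le N}\Big|\frac1{\sqrt n}\sum_{i=1}^n(X_{ij}-EX_{ij})-\xi_j\Big|\Big\|_p\le C(b,p)\Big(\frac Nn\Big)^b.
\]
The error vanishes whenever $N=o(n)$. By Theorem \ref{thm.4}(b), it need not vanish when $N/n$ stays away from zero. For comparison, the Euclidean bounds of \citet{zhai} and \citet{emz} give $N/\sqrt n$ here, up to logarithms.

\section{Proofs}

We write $\preceq$ for the positive semidefinite order, $\hs{\cdot}$ for the Hilbert--Schmidt norm, and $\Pi^\perp=\Id-\Pi$. All projections are orthogonal. For $G\succeq0$ and $\lambda>0$, let
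\[
R_\lambda(G)=G(G+\lambda\Id)^{-1}.
\]
We begin with four elementary facts.

\medskip
\textbf{F1.} \emph{The map $R_\lambda$ is increasing, $R_\lambda(G)\preceq\Id$ and $R_\lambda(G)\preceq G/\lambda$. For a projection $\Pi$, we have $\Pi R_\lambda(G)\Pi\preceq R_\lambda(\Pi G\Pi)$.}

All of this follows from $y^\T R_\lambda(G)y=\min_z\{|y-z|^2+z^\T Gz/\lambda\}$. For the last claim, replace $y,z$ by $\Pi y,\Pi z$.

\medskip
\textbf{F2.} \emph{For $G'\succeq0$, we have $\tr[R_\lambda(G+G')-R_\lambda(G)]\le\min\{\rank G',\tr G'/\lambda\}$.}

The difference lies between $0$ and $\Id$, and by the resolvent identity its rank is at most $\rank G'$. Moreover, the derivative of $\tr R_\lambda(G+tG')$ is $\lambda\tr[(G+tG'+\lambda\Id)^{-2}G']\le\tr G'/\lambda$.

\medskip
\textbf{F3.} \emph{Let $G=\sum_j\pi_jv_jv_j^\T$ be a finite sum with $\pi_j\ge0$, and let $E_T$ be the projection onto the span of $\{v_j:j\in T\}$. There is a probability distribution on the sets $T$, with expectation denoted by $\Av$, such that}
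\[
R_\lambda(G)=\Av E_T,\qquad \Av|T|\le\tr G/\lambda.
\]

This is a known identity for determinantal sampling; see \citet{dkm}. To prove it, let $g_T$ be the Gram determinant of the vectors $\sqrt{\pi_j/\lambda}\,v_j$, $j\in T$. Then $\det(\Id+G/\lambda)=\sum_Tg_T$. Adjoining one more vector $y$ multiplies the left side by $1+y^\T(\Id+G/\lambda)^{-1}y$ and adds $\sum_Tg_T|E_T^\perp y|^2$ to the right side. So, with probabilities proportional to $g_T$, we have $\Av E_T^\perp=(\Id+G/\lambda)^{-1}$. Finally, $|T|=\tr E_T$ when $g_T>0$.

\medskip
\textbf{F4.} \emph{Let $\Pi,\Pi'$ be projections, and let $D$ be diagonal, with independent fair signs on a set $I$ and zeros elsewhere. If $\Pi_{ii}\le x$ for $i\in I$, then for $t\ge0$,}
\[
\Pr\big(\hs{\Pi D\Pi'}^2>2x\tr\Pi'+4xt\big)\le e^{-t}.
\]

The squared norm equals $\rho^\T L\rho$, where $\rho$ is the vector of signs and $L=(\Pi_{ik}\Pi'_{ik})_{i,k\in I}$. Since $0\preceq\Pi'\preceq\Id$, the Schur product theorem gives $0\preceq L\preceq x\Id$. Also $\tr L\le x\tr\Pi'$. With $g$ standard Gaussian,
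\[
Ee^{\rho^\T L\rho/(4x)}=Ee^{g^\T L^{1/2}\rho/\sqrt{2x}}\le Ee^{g^\T Lg/(4x)}\le e^{\tr L/(2x)},
\]
and Markov's inequality applies.

\subsection*{Proof of Theorem \ref{thm.1}}

\emph{Step 1: reduction to random signs.} For $G\succeq0$, with eigenvalues $\mu_a$ and orthonormal eigenvectors $e_a$, and for symmetric $D$, define
\begin{equation}\label{psi}
\Psi(G,D)=\min_{F+F^\T=2D}\tr(FGF^\T)=\sum_{a,b}\frac{2\mu_a\mu_b}{\mu_a+\mu_b}(e_a^\T De_b)^2,
\end{equation}
with $0/0=0$. The equality follows by minimizing over each pair $F_{ab},F_{ba}$ in the eigenbasis. The second expression shows that $\Psi^{1/2}$ is a seminorm in $D$. If $D$ is diagonal and the coordinates are split into blocks, a block diagonal choice of $F$ shows that $\Psi(G,D)$ is at most the sum of the values of $\Psi$ on the diagonal blocks.

Let $S'$ be an independent copy of $S$, built from pairs $(Z_i,\gamma_i)$ with $n<i\le2n$. The function $d_w^2$ is convex, being a partial minimum of a linear function over the cone of joint covariance matrices. By Jensen's inequality it suffices to bound $\|\sup_wd_w^2(S,S')\|_p$. We exchange the $i$th and $(n+i)$th terms according to independent fair signs $\rho_i$, which does not change the law of $(S,S')$. Put
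\[
u_j=\big(\gamma_ih_j(Z_i)\big)_i,\qquad G_w=\sum_jw_ju_ju_j^\T=UU^\T,
\]
where $U$ has columns $\sqrt{w_j}\,u_j$. After the $j$th coordinate is scaled by $\sqrt{w_j}$, the two exchanged matrices $S_1,S_2$ satisfy
\[
S_1+S_2=U^\T U=:\Omega,\qquad S_1-S_2=U^\T DU,\qquad D=\diag(\rho,-\rho).
\]

Let $L$ be the symmetric solution of $L\Omega+\Omega L=S_1-S_2$ that vanishes on the kernel of $\Omega$. For independent $\xi_1\sim N(0,S_1)$ and $\xi_2\sim N(0,S_2)$, the vectors
\[
\xi_1+L(\xi_2-\xi_1)\quad\text{and}\quad\xi_2+L(\xi_1+\xi_2)
\]
have the same covariance. By the triangle inequality, the squared distance between $N(0,S_1)$ and $N(0,S_2)$ is thus at most $4\tr(L\Omega L)$. In the right singular basis of $U$ we have $L_{ab}=\sqrt{\mu_a\mu_b}\,e_a^\T De_b/(\mu_a+\mu_b)$, so $4\tr(L\Omega L)=\Psi(G_w,D)$. We split the coordinates into the two samples. The resulting terms have the same law, so it is enough to bound
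\[
\sup_w\Psi(G_w,\diag\rho),
\]
with the $u_j$ now restricted to $i\le n$.

Until the end of Step 4 we condition on $(Z_i,\gamma_i)_{i\le n}$, and $L^p$ norms refer to $\rho$. Write $m(I)=\sum_{i\in I}\gamma_i^2\le|I|$. For every $I$ and every real $k>0$, there is a subspace $\mathcal L\subset\mathbb R^I$ with
\begin{equation}\label{width}
\dim\mathcal L\le k,\qquad \max_j\operatorname{dist}^2(u_j|_I,\mathcal L)\lesssim m(I)k^{-\alpha}.
\end{equation}
For $k\ge1$ this is (\ref{net}), with $\nu$ proportional to $\sum_{i\in I}\gamma_i^2\delta_{Z_i}$. For $k<1$, or if $m(I)=0$, take $\mathcal L=\{0\}$. Let $\Gamma\ge1$ be the smallest number such that
\begin{equation}\label{Gamma}
\sum_{i\le n}h_j^2(Z_i)\le\Gamma\sigma^22^{-\alpha s},\quad j\in J_s,\ s\ge1.
\end{equation}

\medskip
\emph{Step 2: setting aside points of high leverage.} Let $I_0\subset\{1,\ldots,n\}$ and $m\in(0,n]$ satisfy $m(I_0)\le m$. We restrict all vectors to $I_0$. Put $\beta=(1+\alpha)/2$ and $k_a=cm2^{-a\beta/\alpha}$ for $a=0,1,\ldots$. Let $\Pi_a$ be the projection onto the sum of the subspaces (\ref{width}) for $I_0$ and $k_a,k_{a+1},\ldots$. These projections decrease, are eventually zero, and satisfy
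\begin{equation}\label{flag}
|\Pi_a^\perp u_j|^2\lesssim m^{1-\alpha}2^{\beta a}.
\end{equation}
As $\beta>\alpha$, we can choose $c=c(\alpha)$ so that $\sum_a2^a\rank\Pi_a\le m/2$. Then the set
\[
I_1=\{i\in I_0:(\Pi_a)_{ii}>2^{-a}\text{ for some }a\}
\]
has at most $m/2$ elements. From now on $D$ is the diagonal matrix with entries $\rho_i$ on $I_0\setminus I_1$ and zeros on $I_1$. We will prove
\begin{equation}\label{goal}
\Big\|\sup_w\Psi(G_w,D)\Big\|_p\lesssim\Gamma\sigma^2(m/n)^{(1-\alpha)/2}.
\end{equation}

\medskip
\emph{Step 3: one spectral level.} Fix $J'\subset J$ and $\lambda>0$, and put
\[
r=m^{1-\alpha}/\lambda,\qquad\theta=m/r=\lambda m^\alpha,\qquad\Lambda=\log(e+|J'|/r).
\]
For nonnegative $(\pi_j)_{j\in J'}$ with sum at most one, let $G=\sum_j\pi_ju_ju_j^\T$ and $R=R_\lambda(G)$. We claim that
\begin{equation}\label{level}
\Big\|\sup_\pi\tr(RDRD)\Big\|_p\lesssim r\Lambda\theta^{-\kappa}.
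\end{equation}

Let $1_I$ be the coordinate projection onto $I\subset I_0$. By F1, $\tr(1_IR)\le\tr R_\lambda(1_IG1_I)$. We split the latter trace along the subspace in (\ref{width}) and its orthogonal complement, and use the two upper bounds in F1. This gives
\begin{equation}\label{lev}
\tr(1_IR)\lesssim k+m(I)k^{-\alpha}/\lambda,\quad k>0.
\end{equation}
In particular, $\tr(RDRD)\le\tr R\lesssim m+r$, which proves (\ref{level}) for $\theta\le1$.

Now let $\theta>1$, and let $l\ge0$ be the largest integer with $2^{4l}\le\theta^{1-\alpha}$. For $T\subset J'$, let $E_{b,T}$ be the projection onto the span of $\{\Pi_b^\perp u_j:j\in T\}$, and let
\[
I(T)=\{i\in I_0:(E_{l,T})_{ii}>2^{-l}\},\quad\text{so that}\quad|I(T)|\le2^l|T|.
\]
None of these objects depends on $\pi$ or $\rho$. There are random variables $\zeta,\zeta_l,\zeta_{l+1},\ldots$, with $L^p$ norms $\lesssim1$, such that for all $T,T'\subset J'$, $a\ge l$ and $b\in\{a,a+1\}$,
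\begin{align}
\hs{\Pi_aDE_{b,T}}^2&\le\zeta_a2^{-a}(\Lambda|T|+r),\label{u1}\\
\hs{\Pi_lD1_{I(T)}E_{l,T}}^2&\le\zeta2^{-l}(\Lambda|T|+r),\label{u2}\\
\hs{E_{l,T}D1_{I(T)}^\perp E_{l,T'}}^2&\le\zeta2^{-l}(\Lambda|T|+\Lambda|T'|+r).\label{u3}
\end{align}
To see this, note that $\sum_Te^{-\Lambda|T|}=(1+e^{-\Lambda})^{|J'|}\le e^r$. Apply F4 with $t=\Lambda|T|+r+y$ in the first two cases, and with $t=\Lambda|T|+\Lambda|T'|+2r+y$ in the third. For fixed $a$ and $b$, each union bound over the sets leaves a probability of at most $e^{-y}$. The left sides vanish for empty $T$, and otherwise $y\le y\Lambda|T|$. So the smallest valid multipliers have exponential tails.

By F1, F3 and (\ref{flag}), for each $\pi$ and $b$ there is a distribution on the sets $T$ such that
\begin{equation}\label{dpp}
\Pi_b^\perp R\Pi_b^\perp\preceq\Av E_{b,T},\qquad\Av|T|\lesssim2^{\beta b}r.
\end{equation}
We have $\tr(RDRD)=\hs{R^{1/2}DR^{1/2}}^2$, and we decompose
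\begin{equation}\label{tele}
D=\Pi_l^\perp D\Pi_l^\perp+\sum_{a\ge l}\Big[(\Pi_a-\Pi_{a+1})D\Pi_{a+1}^\perp+\Pi_a^\perp D(\Pi_a-\Pi_{a+1})\Big].
\end{equation}
Multiply by $R^{1/2}$ on both sides. By (\ref{dpp}) and (\ref{u1}), each term in the $a$th bracket then has squared norm at most
\begin{equation}\label{coarse}
\hs{\Pi_aD\Pi_b^\perp R^{1/2}}^2\le\Av\hs{\Pi_aDE_{b,T}}^2\lesssim\zeta_a2^{-(1-\beta)a}\Lambda r,
\end{equation}
with $b=a+1$ or $b=a$.

For the first term of (\ref{tele}), put $Y=\Pi_l^\perp R^{1/2}$. By (\ref{dpp}),
\[
\hs{Y^\T DY}^2\le\Av\hs{E_{l,T}DY}^2.
\]
For each $T$ we split $D$ along $I(T)$, and on $I(T)$ we write $Y=R^{1/2}-\Pi_lR^{1/2}$. This yields
\[
\hs{E_{l,T}DY}\le\hs{E_{l,T}D1_{I(T)}^\perp Y}+\hs{E_{l,T}D1_{I(T)}\Pi_l}+\big(\tr(1_{I(T)}R)\big)^{1/2}.
\]
To the first summand we apply (\ref{dpp}) once more, averaging over $T'$, and then (\ref{u3}). To the second we apply (\ref{u2}). The averaged squares of both are $\lesssim\zeta2^{-(1-\beta)l}\Lambda r$. For the third, (\ref{lev}) with $k=2^{-l}r$ gives
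\[
\Av\tr(1_{I(T)}R)\lesssim2^{-l}r+2^{(1+\beta+\alpha)l}\,\frac{r^{1-\alpha}}\lambda\le r\big(2^{-l}+2^{3l}\theta^{\alpha-1}\big)\le2^{1-l}r.
\]
These bounds and (\ref{coarse}) are free of $\pi$. Adding their square roots and using Minkowski's inequality, we bound the left side of (\ref{level}) by a multiple of $2^{-(1-\beta)l}\Lambda r$. Since $(1-\beta)(1-\alpha)/4=\kappa$, this proves (\ref{level}).

\medskip
\emph{Step 4: summing over spectral levels.} Let $\lambda_0=m^{-\alpha}$ and $R_\lambda=R_\lambda(G_w)$. The coefficient in (\ref{psi}) is at most $2\mu$, where $\mu=\min(\mu_a,\mu_b)$. If $\lambda\le\mu<2\lambda$, then both corresponding eigenvalues of $R_\lambda$ are at least $1/2$. If $\mu<\lambda_0$, then $\mu\le2\lambda_0\mu_a/(\mu_a+\lambda_0)$. Since $\sum_b(e_a^\T De_b)^2\le1$, we obtain
\begin{equation}\label{spec}
\Psi(G_w,D)\le4\lambda_0\tr R_{\lambda_0}+16\sum_{\lambda}\lambda\tr(R_\lambda DR_\lambda D),
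\end{equation}
where $\lambda=\theta\lambda_0$ and $\theta=1,2,4,\ldots$.

Fix such a $\theta$ and put $\tau=n\theta^2/m\ge1$. We write $G_w=G_1+G_2+G_3$ by dividing the indices into three groups.

The matrix $G_1$ collects those $j\in J_s$, over all $s$, with $q_j>2^s\tau/n$. There are at most $2n/\tau$ of them, so
\[
\lambda\rank G_1\le2m^{1-\alpha}/\theta.
\]
All other indices satisfy $w_j\le8^{\eta s}\tau^\eta q_j$. Among these, $G_2$ collects the ones with $2^s>\tau^{2/\alpha}$. By (\ref{Gamma}) and $3\eta\le\alpha/2$,
\[
\tr G_2\le\Gamma\sigma^2\tau^\eta\sum_{2^s>\tau^{2/\alpha}}2^{-\alpha s/2}\lesssim\Gamma\sigma^2\tau^{\eta-1}\le\Gamma m^{1-\alpha}/\theta.
\]
By F1 and F2, the matrix $R_\lambda-R_\lambda(G_3)$ is therefore positive semidefinite, with trace $\lesssim\Gamma m^{1-\alpha}/(\theta\lambda)$. As $D$, $R_\lambda$ and $R_\lambda(G_3)$ are contractions, replacing $G_w$ by $G_3$ lowers $\tr(R_\lambda DR_\lambda D)$ by at most twice this trace.

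The indices in $G_3$ lie in the union $J'$ of the $J_s$ with $2^s\le\tau^{2/\alpha}$. This set does not depend on $w$, and $|J'|\lesssim n\tau^{2/\alpha}$. Their total weight is $\lesssim\tau^{\eta+6\eta/\alpha}$, hence at most $\bar w=C\tau^{7\kappa/32}$ for a suitable $C\ge1$. Since $R_\lambda(G_3)=R_{\lambda/\bar w}(G_3/\bar w)$, we can apply (\ref{level}) at the level $\lambda/\bar w$. We obtain
\begin{align*}
\Big\|\sup_w\lambda\tr(R_\lambda DR_\lambda D)\Big\|_p
&\lesssim m^{1-\alpha}\big(\Gamma/\theta+\bar w^{1+\kappa}\theta^{-\kappa}\log(e\tau)\big)\\
&\lesssim\Gamma m^{1-\alpha}(n/m)^{\kappa/4}\theta^{-\kappa/2},
\end{align*}
where we used $\bar w^{1+\kappa}\log(e\tau)\lesssim\tau^{\kappa/4}$, valid because $\kappa<1/7$. This is summable over $\theta$.

For the first term in (\ref{spec}), use the same division with $\theta=1$, and bound $\tr R_{\lambda_0}(G_3)$ by (\ref{lev}) with $I=I_0$ and $k=m$. The result is $\lambda_0\tr R_{\lambda_0}\lesssim(\Gamma+\bar w)m^{1-\alpha}$. As $\kappa/4\le(1-\alpha)/2$, (\ref{goal}) follows.

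\medskip
\emph{Step 5: conclusion.} Start Step 2 with $I_0=\{1,\ldots,n\}$ and $m=m_0:=\sum_i\gamma_i^2$; the case $m_0=0$ is trivial. Since $m(I_1)\le|I_1|\le m_0/2$, we may repeat it with $I_1$ and $m_0/2$, and so on until no point is left. By the two properties noted after (\ref{psi}), the square roots of the bounds (\ref{goal}) add up. They form a geometric series, so the conditional $L^p$ norm of $\sup_w\Psi(G_w,\diag\rho)$ is $\lesssim\Gamma\sigma^2(m_0/n)^{(1-\alpha)/2}$.

It remains to remove the conditioning. Since $h_j^2\le4$, (\ref{incr}) gives
\[
\log E\exp\Big(\frac14\sum_ih_j^2(Z_i)\Big)\lesssim\sigma^22^{-\alpha s},\quad j\in J_s,\ s\ge1.
\]
Here $\sigma^22^{-\alpha s}\ge\sigma$, so $\Pr(\Gamma>C+y)\le|J|e^{-\sigma y/4}$. As $\log|J|\lesssim\log(en)\lesssim\sigma$, we get $\|\Gamma\|_{2p}\lesssim1$. Finally, $m_0\le n$ and Jensen's inequality give $E(m_0/n)^{p(1-\alpha)}\le(E\gamma_1^2)^{1-\alpha}$. The Cauchy--Schwarz inequality completes the proof. \hfill$\Box$

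\subsection*{Proof of Theorem \ref{thm.2}}

We first record the properties of $\omega$. Put $b_s=\sigma4^{-\eta s}n^{-\eta}$. Then
\begin{equation}\label{om1}
\sum_s\max_{j\in J_s}y_j\le\omega(y),\qquad\omega(0)=\sum_sb_s|J_s|^\eta\lesssim\sigma.
\end{equation}
The maximizers in (\ref{pot}) are interior, and they are determined by the requirement that $y_j+(1-\eta)b_s\pi_j^{-\eta}$ be constant on $J_s$. They are smooth in $y$, and $\nabla\omega=\pi$. Differentiating this requirement shows that the Hessian of $\omega$ is block diagonal, with blocks
\[
\diag(a)-\frac{aa^\T}{\sum_{j\in J_s}a_j},\qquad a_j=\frac{\pi_j^{1+\eta}}{\eta(1-\eta)b_s}\lesssim\frac{w_j(y)}\sigma.
\]
In particular the Hessian is bounded, so $w(\cdot)$ is Lipschitz. Also $q_j\ge\pi_j/2$ and $q_j\ge2^{-s-2}/n$, whence $2^{\eta s}\pi_j\lesssim w_j(y)$. For every covariance matrix $C$ it follows that
\begin{equation}\label{om2}
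\tr(\nabla^2\omega\,C)\lesssim\sigma^{-1}\sum_jw_jC_{jj},\qquad
\pi^\T C\pi\le\Big(\sum_j\pi_jC_{jj}^{1/2}\Big)^2\lesssim\sum_jw_jC_{jj},
\end{equation}
the last step by Cauchy--Schwarz and $\sum_s2^{-\eta s}\lesssim1$.

Let $\Xi(t)=\sum_jw_j(\Delta(t))C_{jj}(t)$. For fixed $n$ and $\F$, the matrices $C(t)$ are uniformly bounded. So $\Xi(t)$ differs from the left side of (\ref{steer}) by at most a fixed multiple of $|\Delta(t)-\Delta([t])|$. This tends to zero in $L^p$ with the mesh, uniformly in $t\le t_0$. By Theorem \ref{thm.1} and (\ref{rep}), we may therefore choose, for any given $t_0$, a grid for which
\[
\int_0^{t_0}\|\Xi(t)\|_p\,\dd t\lesssim\sigma^2.
\]
It\^o's formula, (\ref{om1}), (\ref{om2}) and the Burkholder--Davis--Gundy inequality now give
\[
\|\omega(\Delta(t_0))\|_p\lesssim\sigma+\Big(\int_0^{t_0}\|\Xi\|_p\,\dd t\Big)^{1/2}+\frac1\sigma\int_0^{t_0}\|\Xi\|_p\,\dd t\lesssim\sigma.
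\]
The laws of $M$ and $\widetilde M$ do not depend on $O$, and both converge in $L^p$. Since $\omega$ is Lipschitz, taking $t_0$ large enough yields $\|\omega(\Delta(\infty))\|_p\lesssim\sigma$.

Using fresh randomness, extend $\widetilde M(\infty)$ to a centered Gaussian process $\widetilde M[g]$ on the span of $\Hc$, with covariance $nQ(gg')$. It remains independent of the data. Since $Q(h_fh_g)=\frac12(P(fg)-Pf\,Pg)$, the process $B'(f)=\sqrt{2/n}\,\widetilde M[h_f]$ is a $P$-Brownian bridge. For $h\in\Hc_{s^*}$, each of $h$ and $-h$ is a sum of one function from every $J_s$. So by (\ref{om1}), the coupling error on $\Hc_{s^*}$ is at most $\omega(\Delta(\infty))$.

For $h\in\Hc$, let $h^*$ be a nearest element of $\Hc_{s^*}$. The differences $g=h-h^*$ are bounded by $2$, have uniform covering numbers $\lesssim\delta^{-2V}$, and satisfy $nQg^2\lesssim\sigma^22^{-\alpha s^*}\le2\sigma$. We use the following local maximal inequality. For a uniformly bounded class with polynomial uniform covering numbers and $nQg^2\le b$, where $b\ge1$,
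\[
\Big\|\sup_g\Big|\sum_{i=1}^n\varepsilon_ig(Z_i)\Big|\Big\|_p\lesssim\sqrt{b\log(en)}+\log(en).
\]
See Corollary 5.1 of \citet{cck} for the mean, and Theorem 2.14.5 of \citet{vw} for higher moments. The same bound holds for $\sup_g|\widetilde M[g]|$, by Dudley's entropy bound and Gaussian concentration. With $b\lesssim\sigma$, both remainders are $\lesssim\sigma$, as required. \hfill$\Box$

\subsection*{Proof of Theorem \ref{thm.3}}

We may assume $p\ge2$. Suppose first that $\F$ is finite. Let $S_n=\sqrt n\,\Gn$, and let $\varrho(n)$ be the infimum of $\|\max_f|S_n(f)-\sqrt nB_P(f)|\|_p$ over all couplings.

From the pair $Z_i$, keep $X_i$ if $\varepsilon_i=1$ and $X_{n+i}$ otherwise. The retained observations form an i.i.d.\ sample from $P$, whose centered sum is
\[
\tfrac12S_{2n}(f)+\sum_{i=1}^n\varepsilon_ih_f(Z_i).
\]
Let $B'$ be as in Theorem \ref{thm.2}. Construct a bridge $B''$ that nearly attains $\varrho(2n)$, from $S_{2n}$ and fresh randomness. As $B'$ is independent of $X_1,\ldots,X_{2n}$, the two bridges are independent, and $(B'+B'')/\sqrt2$ is a $P$-Brownian bridge. Consequently
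\[
\varrho(n)\le\tfrac12\varrho(2n)+Cn^{(1-\alpha)/2}.
\]
For a finite class $\varrho(n)=O(\sqrt n)$, so $2^{-k}\varrho(2^kn)\to0$. Iteration gives $\varrho(n)\lesssim n^{(1-\alpha)/2}$, which is the assertion.

In general, exhaust $\F_0$ by finite subclasses, and extend each of the resulting couplings to $\mathbb R^{\F_0}\times\mathbb R^{\F_0}$ by conditional distributions. These laws have fixed margins, so they are tight in the product topology. A weak limit satisfies the required bound on each finite subclass, and hence on $\F_0$ by monotone convergence. Since $\mathbb R^{\F_0}$ is a Polish space, its second component can be generated from the first and an independent uniform variable. Extend this component to $\F$ by $L^2(P)$-continuity. By A1 and dominated convergence, the suprema over $\F$ and $\F_0$ agree. \hfill$\Box$

\subsection*{Proof of Theorem \ref{thm.4}}

Write $\mathbb D=\Gn-B_P$. In this proof, constants depend on $d$ or $a$ only. Let $\varphi_1,\ldots,\varphi_N$ be nonnegative functions with disjoint supports and a common distribution under $P$. Suppose that $N/n$, $nP\varphi_1$ and $nP\varphi_1^2$ are bounded away from zero and infinity. We claim that, with probability tending to one,
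\begin{equation}\label{pos}
\sum_{b=1}^N|\mathbb D(\varphi_b)|\ge c\sqrt n.
\end{equation}
Indeed, $\Gn(\varphi_b)\ge-\sqrt nP\varphi_b$, so the sum is at least $\sum_b(-B_P(\varphi_b)-\sqrt nP\varphi_b)_+$, whose law does not depend on the coupling. We may represent $B_P(\varphi_b)=\xi_b-\xi P\varphi_b$, with $\xi$ standard normal and the $\xi_b$ i.i.d.\ $N(0,P\varphi_1^2)$. The terms with $\xi$ contribute $O_P(1)$ in total. The variables $(-\sqrt n\,\xi_b-nP\varphi_b)_+$ are i.i.d., with mean bounded below and variance bounded above. Chebyshev's inequality gives (\ref{pos}).

For part (b), let $N$ be the largest power of two not exceeding $an$, and let the $\varphi_b$ be the indicators of the dyadic intervals of length $1/N$. They are linear combinations of $\chi_1,\ldots,\chi_N$, so $\mathbb D(\varphi_b)$ is defined by linearity. Parseval's identity and (\ref{pos}) give
\[
\sum_{k\le N}\mathbb D(\chi_k)^2=N\sum_b\mathbb D(\varphi_b)^2\ge\Big(\sum_b|\mathbb D(\varphi_b)|\Big)^2\ge c^2n,
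\]
and (b) follows.

For part (a), let $H_{z,t}=\{x:z^\T x\ge t\}$ for unit vectors $z$ and $|t|\le\sqrt d$. For almost all $(z,t)$, either $H_{z,t}$ or the closure of its complement belongs to $\mathcal U_d$, and the boundary contains no observation. Setting $B_P(H_{z,t})=-B_P(H_{-z,-t})$ in the second case, we have $|\mathbb D(H_{z,t})|\le\sup_{\mathcal U_d}|\mathbb D|$ for almost all $(z,t)$.

Let $\psi$ be smooth with compact support. Fourier inversion in polar coordinates gives
\[
\psi(x)=\int\psi_z(z^\T x)\,\dd z,\qquad\psi_z(t)=\frac1{2(2\pi)^d}\int_{\mathbb R}\widehat\psi(uz)|u|^{d-1}e^{iut}\,\dd u.
\]
So on $[0,1]^d$, the function $\psi$ differs by a constant from $\iint\psi_z'(t)1_{H_{z,t}}\,\dd t\,\dd z$, where $t$ runs over $[-\sqrt d,\sqrt d]$. The corresponding integral of $\Gn(H_{z,t})$ equals $\Gn(\psi)$, and that of $B_P(H_{z,t})$ extends $B_P$ linearly to such $\psi$, with the correct covariance. By Cauchy--Schwarz and Plancherel's identity in $t$,
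\begin{equation}\label{radon}
|\mathbb D(\psi)|\le C\sup_{\mathcal U_d}|\mathbb D|\,\Big(\int_{\mathbb R^d}|\widehat\psi(y)|^2|y|^{d+1}\,\dd y\Big)^{1/2}.
\end{equation}

Fix a smooth nonzero $\varphi\ge0$ with compact support in $(0,1)^d$. Put $\ell=\lceil n^{1/d}\rceil$ and $\varphi_b(x)=\varphi(\ell x-b)$ for $b\in\{0,\ldots,\ell-1\}^d$, and take $\psi=\sum_b\operatorname{sign}(\mathbb D(\varphi_b))\varphi_b$. The supports are disjoint, so $\int|\widehat\psi|^2\le C$ and $\int|\widehat\psi|^2|y|^{2d+2}\le C\ell^{2d+2}$. By Cauchy--Schwarz, the integral in (\ref{radon}) is at most $C\ell^{d+1}$. Together with (\ref{pos}), this shows that
\[
\sup_{\mathcal U_d}|\mathbb D|\ge c'\sqrt n\,\ell^{-(d+1)/2}\ge c''n^{-1/(2d)}
\]
with probability tending to one. \hfill$\Box$

\end{document}
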